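\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\cA{{\cal A}}
\def\cD{{\cal D}}
\def\cU{{\cal U}}
\def\Pf{\operatorname{Pf}}
\def\Ad{\operatorname{Ad}}
\def\df{\bfseries\itshape}

\begin{document}

\begin{center}
{\Large\scshape Quantization of arbitrary Dirac structures}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Introduction}

Let $\phi$ be a closed 3-form on a connected manifold $M$ and let $L\subset TM\oplus T^*M$ be a $\phi$-Dirac structure (our conventions are in the appendix). \v Severa \cite{S1} quantized $L$ to a stack of algebras when it is the graph of a formal bivector $\pi=O(\hbar)$ and the periods of $\phi$ lie in $2\pi i\Z$. Bressler, Gorokhovsky, Nest and Tsygan \cite{BGNT} proved that such bivectors classify the deformations of a gerbe. In \cite{S2} \v Severa treated formal deformations of regular Dirac structures, and asked whether the remaining ones can be quantized. Recently Ait Mohamed and Mayrand \cite{AM} quantized reduced spaces of Dirac manifolds, assuming that $L\cap TM$ has constant rank. These results do not quantize the Cartan--Dirac structure of a simple Lie group. Nor do they quantize a general twisted Poisson structure, since the $\hbar$-linear term of a formal twisted Poisson structure is always Poisson.

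Here we quantize every Dirac structure. Deformation quantization replaces a Poisson structure $\pi$ by $\hbar\pi$. We accordingly replace $L$ by $\{(X,\xi/\hbar):(X,\xi)\in L\}$, so the 3-form becomes $\phi/\hbar$; this is the sense in which we answer the question of \cite{S2}. Both $L$ and $\phi$ may depend formally on $\hbar$. Their values $L_0$, $\phi_0$ at $\hbar=0$ are arbitrary, and are real until Section~\ref{complex}. The case of \cite{S1} is the one where $\phi_0=0$ and $L_0$ is the graph of a bivector.

A quantization of $L$ will be a tight family of $*$-products, in the sense of Kontsevich \cite{K2} and \v Severa. It is indexed by a manifold $B$ with a surjective submersion $r:B\to M$, its 3-form is $r^*\phi/\hbar$, and its semiclassical limit restricts to the pullback of $L_0$ (see Section~\ref{tight}).

\begin{theorem}\label{existence}
Every Dirac structure has a quantization indexed by a submersion $r:B\to M$ with connected and simply connected fibres.

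Suppose that the periods of $\phi/\hbar$ lie in a subgroup $\Gamma\subset\hbar^{-1}\C[[\hbar]]$ with $\Gamma\cap\C[[\hbar]]\subset2\pi i\Z$; this is automatic if $\phi$ does not depend on $\hbar$. Then the quantization gives a stack of algebras on $M$. With no condition on the periods, $B$ can be chosen, still with such fibres, so that it gives a sheaf of algebras on $M$.
\end{theorem}

\begin{theorem}\label{uniqueness}
Two quantizations of $L$ produced by our construction, indexed by $B_1$ and $B_2$, become isomorphic when they are pulled back to $B_1\times_MB_2$ and tensored with suitable bundles of Weyl algebras.
\end{theorem}

One would most like to take $B=M$, as in \cite{S1}. This is impossible in general, and the obstruction is a class $\kappa(L)\in K^{-1}(M)$.

\begin{theorem}\label{obstruction}
If $L$ has a quantization indexed by $r:B\to M$, then $r^*\kappa(L)=0$. For compact $M$, a quantization with $B=M$ exists if and only if $\kappa(L)=0$. On any $M$ it exists if $L_0$ is twisted Poisson or regular. For the Cartan--Dirac structure of a compact simple group, no quantization is indexed by a submersion with 2-connected fibres.
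\end{theorem}

So the connectivity in Theorem~\ref{existence} is optimal. In Section~\ref{complex} we allow complex coefficients, which extends the first two theorems to generalized complex manifolds. Even then $B=M$ is not always possible.

The idea is the following. After adding a few variables, $L$ can be made Poisson at any point by a gauge transformation. The 2-forms that do this form a hypersurface complement in a vector space. Instead of choosing one of them, we use a whole component of this complement as the space of indices. We get a tight Poisson family, and the Formality theorem \cite{K1} applies to it in spite of the pole. The passage from Poisson families to $*$-product families is that of \cite{K2,S1}, and working near a zero section goes back to Fedosov \cite{Fe} and to \cite{CFT}. Theorem~\ref{obstruction} is modelled on the theorem of Giroux and Latour \cite{Gi,La} on generating forms of Lagrangian immersions. Alekseev and Meinrenken \cite{AlM} attached a Dixmier--Douady class to the same orthogonal transformation that defines $\kappa(L)$.

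\section{Tight families with a pole}\label{tight}

Let $q:V\to B$ be a real vector bundle, and identify $B$ with its zero section. All objects on $V$ are germs along $B$. For a series in $\hbar$, the coefficients are defined on a common neighbourhood and may be complex.

Let $\psi$ be a closed 3-form on $B$. A {\df $\psi$-tight Poisson family} is a $q^*\psi$-Dirac structure $\Lambda$ on $V$ that is transversal to $\ker dq\oplus q^*T^*B$. In a local trivialization of $V$ it has the form
\begin{equation}\label{graph}
\Lambda=\bigl\{\bigl(X+\sigma_1(X)+\tilde\sigma_0\lambda,\ \lambda-\lambda\circ\sigma_1+\sigma_2(X,\cdot)\bigr):X\in TB,\ \lambda\in V^*\bigr\},
\end{equation}
where $\sigma_k$ is a $k$-form on $B$ with values in $(2-k)$-vector fields on the fibre. Under a change of trivialization, $\sigma_0$ and $\sigma_2$ behave as tensors and $\sigma_1$ as a connection. We use the known fact (\cite[\S3]{S1}, \cite[Lemma 3.1]{S2}, see also \cite{Vo}) that (\ref{graph}) is a $q^*\psi$-Dirac structure exactly when $\sigma=\sigma_0+\sigma_1+\sigma_2$ satisfies
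\begin{equation}\label{MC}
d\sigma+\tfrac12[\sigma,\sigma]=\psi .
\end{equation}
If $\Lambda|_B$ contains no non-zero covector conormal to $B$, then $\Lambda$ pulls back to a $\psi$-Dirac structure on $B$. We call it the {\df trace} of $\Lambda$.

Let $\cA$ be the sheaf on $B$ of germs of elements of $C^\infty(V)[[\hbar]]$, and let $\chi\in\hbar^{-1}\Omega^3(B)[[\hbar]]$ be closed. A {\df $\chi$-tight family of $*$-products} consists of
\begin{enumerate}
\item a $*$-product $\gamma_0$ on $\cA$, with unit $1$, given by bidifferential operators along the fibres,
\item a connection $\nabla$ acting on $(\cA,*)$ by derivations, locally $\nabla=d+\gamma_1$ with $\gamma_1$ a power series of differential operators along the fibres,
\item a 2-form $\gamma_2\in\hbar^{-1}\Omega^2(B,\cA)$,
\end{enumerate}
such that
\begin{equation}\label{tighteq}
\nabla^2u=[u,\gamma_2]_*\quad(u\in\cA),\qquad\nabla\gamma_2=\chi .
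\end{equation}
Associativity, the Leibniz rule and (\ref{tighteq}) are the components of the equation $d\gamma+\frac12[\gamma,\gamma]=\chi$ for the Gerstenhaber bracket. This is the definition of \cite[\S2]{S1}, except that $\gamma_1$ need not be $O(\hbar)$, and $\gamma_2$ and $\chi$ may have a simple pole.

Modulo $\hbar$, the expressions $\hbar^{-1}[\ ,\ ]_*$, $\gamma_1$ and $\hbar\gamma_2$ give $\sigma_0$, $\sigma_1$ and $\sigma_2$ of a tight Poisson family, the {\df semiclassical limit}. A {\df quantization of $L$ indexed by $r:B\to M$} is an $r^*\phi/\hbar$-tight family of $*$-products whose semiclassical limit is real and has trace $r^!L_0$. Since $r$ is a surjective submersion, a quantization determines $L_0$.

An {\df isomorphism} from a family $\gamma'$ to a family $\gamma$ is a pair $(T,\alpha)$. Here $T:\cA'\to\cA$ is an algebra isomorphism, composed of a fibre-preserving diffeomorphism fixing $B$ and a series $1+O(\hbar)$ of differential operators along the fibres. The form $\alpha$ lies in $\hbar^{-1}\Omega^1(B,\cA)$, its polar part vanishes on $B$, and
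\begin{equation}\label{iso}
T\nabla'T^{-1}=\nabla+[\alpha,\cdot\,]_*,\qquad T\gamma_2'=\gamma_2-\nabla\alpha-\alpha*\alpha .
\end{equation}

Here is a basic example. Let $(W,\varpi)$ be a symplectic vector bundle over $B$ with a symplectic connection $D$, and put $\theta_W=\frac12\varpi(w,Dw)$. The graph $\Lambda_W$ of $d\theta_W$ is a $0$-tight Poisson family. In a symplectic frame, $\sigma_0^W$ is constant, $\sigma_1^W$ is the linear vector field given by $D$, and $\sigma_2^W$ is the quadratic Hamiltonian of the curvature. The Moyal product, $D$ and $\sigma_2^W/\hbar$ form a $0$-tight family ${\cal W}(W)$, the {\df bundle of Weyl algebras}.

Poisson families on $V$ and $W$ can be added to give a family on $V\oplus W$, by adding their $\sigma$'s. Similarly, $*$-product families can be tensored, by tensoring the $\gamma_0$'s and adding the $\gamma_1$'s and the $\gamma_2$'s.

\begin{proposition}\label{Q}
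To every $\psi$-tight Poisson family $\Lambda$, depending formally on $\hbar$, one can assign a $\psi/\hbar$-tight family of $*$-products $Q(\Lambda)$ whose semiclassical limit is $\Lambda$ modulo $\hbar$. The assignment commutes with pullbacks $B'\to B$ and with isomorphisms of vector bundles, and $Q(\Lambda+\Lambda_W)=Q(\Lambda)\otimes{\cal W}(W)$.
\end{proposition}

The proof is postponed to Section~\ref{formality}.

\section{Tight Poisson families with a given trace}\label{models}

Let $r:B\to M$ be a surjective submersion and $V\to B$ a vector bundle. Choose a map $f:V\to M$ with $f|_B=r$, and a 1-form $\theta$ on $V$, real modulo $\hbar$, that vanishes at the points of $B$. Let $H$ be the radial homotopy operator of $V$. Thus $dH\zeta=\zeta$ for a closed form $\zeta$ whose pullback to $B$ is zero, and $H\zeta$ always vanishes at the points of $B$. Following \cite[\S4]{S1}, put
\begin{equation}\label{model}
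\beta=H(q^*r^*\phi-f^*\phi)+d\theta,\qquad\Lambda=\tau_\beta f^!L .
\end{equation}
The map $f$ is a submersion near $B$, and $f^*\phi+d\beta=q^*r^*\phi$. Hence $\Lambda$ is a $q^*r^*\phi$-Dirac structure. The pullback of $\beta$ to $B$ is zero, so $\Lambda$ pulls back to $r^!L$ on $B$. It contains no non-zero conormal covector because $r$ is a submersion. We call $(V,f,\theta)$ a {\df model} of $L$ if $\Lambda$ is a tight Poisson family.

This is a matter of linear algebra. Let $E$ be a vector bundle and $L'\subset E\oplus E^*$ a Lagrangian subbundle. A {\df generating triple} for $L'$ is a vector bundle $V$ with a map $a:V\to E$ and a skew form $\omega$ on $V$, such that
\begin{equation}\label{N}
(av,\xi)\in L'\ \text{ and }\ a^*\xi+\omega(v,\cdot)=0\quad\Longrightarrow\quad v=0,\ \xi=0 .
\end{equation}
Let $\rho:L'\to E$ be the projection. The case $v=0$ of (\ref{N}) says that
\begin{equation}\label{onto}
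a(V)+\rho(L')=E .
\end{equation}

Given $(V,f,\theta)$, let $a$ and $\omega$ be the restrictions of $df$ and of $d\theta\bmod\hbar$ to $V\subset TV|_B$. The elements of $\Lambda$ are $(Z,f^*\xi+\iota_Z\beta)$ with $(f_*Z,\xi)\in L$. Along $B$ and modulo $\hbar$, such an element lies in $\ker dq\oplus q^*T^*B$ when $Z=v$ is vertical and $a^*\xi+\omega(v,\cdot)=0$. Transversality is an open condition, and it can be tested modulo $\hbar$. So \emph{$(V,f,\theta)$ is a model if and only if $(V,a,\omega)$ is a generating triple for $r^*L_0\subset r^*TM\oplus r^*T^*M$.} Every generating triple comes from a model: choose a metric on $M$ and a connection $D$ on $V$, and put
\begin{equation}\label{standard}
f(v)=\exp(av),\qquad\theta=\theta_\omega:=\tfrac12\omega(v,Dv).
\end{equation}

There are two obvious examples with $B=M$. If $L_0$ is the graph of a bivector, take $(TM,\mathrm{id},0)$. If $L_0$ is regular, take for $V$ a complement of $\rho(L_0)$ in $TM$, with $a$ the inclusion and $\omega=0$.

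\begin{proposition}\label{universal}
Every Dirac structure has a model over a submersion $r:B\to M$ with connected and simply connected fibres.
\end{proposition}

\begin{proof}
At a point of $M$ we can write
$$L_0=\{(X,\xi):X\in F,\ \xi|_F=\epsilon(X,\cdot)\},$$
with $F=\rho(L_0)$ and $\epsilon\in\bigwedge^2F^*$. The forms $s$ with $\iota_Xs+\xi\wedge s=0$ for all $(X,\xi)\in L_0$ are the multiples of $e^{-\epsilon}\wedge\nu$, where $\nu$ spans the top exterior power of the annihilator of $F$. They make up a smooth line bundle $S\subset\bigwedge T^*M$, the pure spinor line (see \cite{Gu}). In particular the parity of $\dim F$ is constant. Put
$$\ell=S^*\otimes\det T^*M,\qquad V=TM\oplus\ell\oplus\R^k,$$
where $k=0$ if $\dim F$ is odd and $k=1$ if it is even. Let $a:V\to TM$ be the projection. Then $F'=a^{-1}F$ has even dimension $2j\ge2$, where $j$ depends on the point.

We claim that $\omega$ satisfies (\ref{N}) exactly when $(\omega+a^*\epsilon)|_{F'}$ is nondegenerate. If $(v,\xi)$ solves the equations in (\ref{N}), then $v$ is in the kernel of this form, and $v=0$ forces $\xi=0$. Conversely, let $v$ be in the kernel. Then $-\omega(v,\cdot)$ vanishes on $\ker a$, so it equals $a^*\xi$ for some $\xi$, and $(av,\xi)\in L_0$.

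The top component of $e^{-\omega}\wedge a^*s$, for $s\in S$, is an element
$$\Pf(\omega)\in S^*\otimes\det V^*=\ell\otimes\ell^*=\R .$$
So $\Pf$ is a smooth function on $\bigwedge^2V^*$. On each fibre it is a non-zero multiple of the Pfaffian of $(\omega+a^*\epsilon)|_{F'}$. Define
$$B=\{\omega\in{\textstyle\bigwedge^2}V^*:\Pf(\omega)>0\},$$
and let $r$ be the projection. On $B$ we have the generating triple formed by $r^*V$, $a$ and the tautological $\omega$.

A fibre of $r$ is the product of a vector space with the set of symplectic forms on $F'$ that induce a given orientation. This set is $GL^+(2j,\R)/Sp(2j,\R)\simeq SO(2j)/U(j)$. It is connected, and it is simply connected because $\pi_1U(j)\to\pi_1SO(2j)$ is onto.
\end{proof}

\section{Quantization of Dirac structures to tight families and to stacks}\label{stacks}

For any model, $Q(\Lambda)$ is a quantization of $L$. This is the construction meant in Theorem~\ref{uniqueness}. Proposition~\ref{universal} thus proves the first assertion of Theorem~\ref{existence}.

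We now pass to stacks. In \cite{S1} this is done by integrating $\gamma_1$ along edges and $\gamma_2$ over triangles. Here the parallel transport would leave the germ and $\gamma_2$ has a pole, so we keep the connection inside the algebra.

Suppose that $\chi=r^*\phi/\hbar$ has a primitive $\mu\in\hbar^{-1}\Omega^2[[\hbar]]$ on an open subset of $B$, and put $R=\mu-\gamma_2$. Then $\nabla^2=[R,\cdot\,]_*$ and $\nabla R=0$. Let $\cD_\mu$ be the sheaf of algebras generated by $\cA$ and by symbols $p_X$, linear over $C^\infty(B)$ in the vector field $X$, with relations
$$[p_X,u]=\hbar\nabla_Xu,\qquad[p_X,p_Y]=\hbar\,p_{[X,Y]}+\hbar^2R(X,Y).$$

In coordinates on $B$, the ordered monomials in $p_1,\dots,p_d$ form a basis of $\cD_\mu$ over $\cA$. To see it, adjoin the $p_k$'s one at a time, as Ore extensions for the derivations $u\mapsto\hbar\nabla_ku$, $p_j\mapsto\hbar^2R_{kj}$ ($j<k$). These formulas respect the earlier relations of the first type because $\nabla^2=[R,\cdot\,]_*$, and those of the second type because $\nabla R=0$. As $\hbar^2R=O(\hbar)$, the algebra $\cD_\mu$ is a flat deformation of the functions on $V\times_BT^*B$ that are polynomial along $T^*B$. The tight family can be read off from its relations. An isomorphism (\ref{iso}) extends to these algebras by $p_X\mapsto p_X+\hbar\alpha(X)$.

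Let $\Gamma$ be as in Theorem~\ref{existence}; if $\phi$ does not depend on $\hbar$ we may take $\Gamma=\hbar^{-1}\C$. On a good cover $\{M_i\}$ of $M$ choose forms, with at most simple poles in $\hbar$, such that
$$d\mu_i=\phi/\hbar,\qquad\mu_j-\mu_i=d\alpha_{ij},\qquad\alpha_{ij}+\alpha_{jk}=\alpha_{ik}-dg_{ijk}.$$
The constants $g_{ijk}+g_{ikl}-g_{jkl}-g_{ijl}$ form a \v Cech cocycle whose periods are, up to sign, those of $\phi/\hbar$. After adding constants to the $g_{ijk}$'s we may assume that it has values in $\Gamma$. As in \cite{S1}, these data are a choice. We pull them back by $r$ without changing the notation. The maps
$$T_{ij}:\cD_{\mu_j}\to\cD_{\mu_i},\qquad u\mapsto u,\quad p_X\mapsto p_X+\hbar\alpha_{ij}(X),$$
are isomorphisms.

Next we adjoin oscillating exponentials, as is usual in WKB analysis (compare \cite{Ts}). The sheaf of additive groups $\hbar^{-1}C^\infty_M[[\hbar]]$ acts on $r_*\cD_{\mu_i}$: an element $g$ fixes $\cA$ and sends $p_X$ to $p_X-\hbar X(g)$. Form the crossed product, and write $e^g$ for the element corresponding to $g$. For $g\in C^\infty_M[[\hbar]]$ and $c\in\Gamma$, the automorphism defined by $g+c$ is the conjugation by the function $\exp g\in\cA$. This function depends only on $g+c$, since $\Gamma\cap\C[[\hbar]]\subset2\pi i\Z$. So the elements $e^{g+c}\exp(-g)$ form a central subgroup, and we set them equal to $1$.

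Call the resulting sheaf of algebras ${\cal R}_i$. Its stalks are free modules over those of $r_*\cD_{\mu_i}$, with bases indexed by the stalks of $\hbar^{-1}C^\infty_M[[\hbar]]/(C^\infty_M[[\hbar]]+\Gamma)$. Extend $T_{ij}$ by $e^g\mapsto e^g$. By construction
$$T_{ij}T_{jk}=\Ad(e^{g_{ijk}})\,T_{ik},\qquad e^{g_{ijk}}e^{g_{ikl}}=T_{ij}(e^{g_{jkl}})\,e^{g_{ijl}} .$$
These are the gluing conditions for a stack of algebras on $M$ \cite{Ka}.

Now let the periods be arbitrary. Let $\Sigma\subset M$ be the codimension 3 skeleton of a smooth triangulation. Its complement retracts to a 2-dimensional complex, so $\phi$ is exact there. Choose geodesic balls $N_x$ around the points $x\in M$, with continuously varying radius below the injectivity radius, and put
$$Z=\{(x,z):z\in N_x\setminus\Sigma\}.$$
By general position, the fibres of the first projection $Z\to M$ are connected and simply connected. The two projections are homotopic, so the pullback of $\phi$ by the first one is exact. Replace $B$ by $B\times_MZ$ and pull the model back. The fibres are still connected and simply connected, and $\chi$ has a global primitive $\mu$. Then $r_*\cD_\mu$ is a sheaf of algebras on $M$, and no exponentials are needed. This completes the proof of Theorem~\ref{existence}.

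\medskip
Let us see how the result of \cite{S1} is recovered. Given a formal $\phi'$-Poisson structure $\pi=O(\hbar)$, take for $L$ the graph of $\pi/\hbar$, with $\phi=\hbar\phi'$. Use the model $(TM,\exp,0)$, for which reality plays no role. Then $(f,q)$ identifies $V$ with a neighbourhood of the diagonal in $M\times M$, and $\hbar\sigma_0+\sigma_1+\hbar^{-1}\sigma_2$ is the Poisson family of \cite[\S4]{S1}. Since $\beta=O(\hbar)$, in the product coordinates $\gamma_1=O(\hbar)$ and $\gamma_2$ has no pole. So $Q(\Lambda)$ is a $\phi'$-tight family in the original sense, and \cite[\S5]{S1} applies to it.

A deformation of the gerbe can also be found among the modules over our stack. Take $\Gamma=2\pi i\Z$ and gluing data without poles. The formula $p_Xu=\hbar(\nabla_Xu+u*\alpha(X))$, for $\alpha\in\Omega^1(B,\cA)$, makes $\cA$ a left $\cD_\mu$-module exactly when
$$Y:=\nabla\alpha-\alpha*\alpha-R=0 .$$
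For any $\alpha$ we have $\nabla Y=[\alpha,Y]_*$. Modulo $\hbar$ the product is commutative and $\nabla$ is the de Rham differential of the second factor of $M\times M$. Hence the Poincar\'e lemma on a product of balls, used order by order, solves $Y=0$. In the same way it shows that two solutions give locally isomorphic modules. The endomorphisms are the right multiplications by solutions of $\nabla u=[\alpha,u]_*$, and these correspond bijectively to their restrictions to the diagonal. So these modules form a stack whose local algebras are $*$-products on $M$, and which reduces modulo $\hbar$ to the gerbe with cocycle $\exp g_{ijk}$.

In general one cannot expect local algebras as small as $C^\infty(M)[[\hbar]]$, because a bivector with $[\pi,\pi]\ne0$ is not the first-order commutator of an associative product.

\section{Independence of the choices}\label{choices}

We first compare generating triples, and then the corresponding quantizations. If $(W,\varpi)$ is a symplectic bundle and $(V,a,\omega)$ is a generating triple, so is $(V\oplus W,a\oplus0,\omega\oplus\varpi)$. We call it a {\df stabilization}.

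\begin{lemma}\label{stable}
Any two generating triples for $L'\subset E\oplus E^*$ have stabilizations that are homotopic through generating triples.
\end{lemma}

\begin{proof}
We use two operations on a triple $(Z,a,\omega)$.

(a) Given a bundle map $(X,\zeta):Z\to L'$, put $a'=a+X$ and
$$\omega'(z,z')=\omega(z,z')+\langle\zeta z',az\rangle-\langle\zeta z,az'\rangle-\langle\zeta z,Xz'\rangle .$$
This form is skew because $L'$ is isotropic. We have $(az,\xi)\in L'$ if and only if $(a'z,\xi+\zeta z)\in L'$. In that case isotropy gives $\langle\xi,Xz'\rangle+\langle\zeta z',az\rangle=0$, and therefore
$$\langle\xi+\zeta z,a'z'\rangle+\omega'(z,z')=\langle\xi,az'\rangle+\omega(z,z').$$
So one triple is generating if and only if the other is. Scaling $(X,\zeta)$ gives a homotopy between them.

(b) Suppose that $Z=N\oplus Z_0\oplus N'$, that $a|_N=0$ and $\omega(N,N\oplus Z_0)=0$, that $\omega$ pairs $N$ perfectly with $N'$, and that the restriction of the triple to $Z_0$ is generating. Then $Z$ is generating. Indeed, evaluating the equation in (\ref{N}) on $N$, on $Z_0$ and on $N'$ shows in turn that the $N'$-component of $z$ vanishes, that its $Z_0$-component and $\xi$ vanish, and that its $N$-component vanishes. The hypotheses persist when we scale $a|_{N'}$ and $\omega|_{N'\times(Z_0\oplus N')}$ to zero. So $Z$ is homotopic to the stabilization of $Z_0$ by $N\oplus N'$.

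Now let $(V_i,a_i,\omega_i)$, $i=1,2$, be generating. By (\ref{onto}),
$$W=\{(v_1,v_2,\xi):(a_1v_1-a_2v_2,\xi)\in L'\}$$
is a vector bundle of rank $\operatorname{rk}V_1+\operatorname{rk}V_2$, and its projection to $V_1$ is onto. Put
$$\varpi(w,w')=\omega_1(v_1,v_1')-\omega_2(v_2,v_2')+\langle\xi,a_1v_1'\rangle-\langle\xi',a_2v_2\rangle .$$
This is skew, as $\varpi(w,w)=\langle\xi,a_1v_1-a_2v_2\rangle=0$. On $Z=W\oplus V_2$, with elements $(w,y)$, consider the triple given by $a=a_2y$ and $\omega=\varpi\oplus\omega_2$. Apply (a) with $(X,\zeta)=(a_1v_1-a_2v_2,\xi)$. On the subbundle $C=\{y=v_2\}$, substitution gives
$$a'=a_1v_1,\qquad\omega'=\omega_1(v_1,v_1').$$
Let $N\subset C$ be given by $v_1=0$, let $Z_0\cong V_1$ be a complement of $N$ in $C$, and let $N'=0\oplus V_2$. The pairing of an element of $N$ with $y'\in N'$ is
$$\omega_2(v_2,y')-\langle\xi,a_2y'\rangle,\qquad\text{where }(a_2v_2,-\xi)\in L'.$$
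By (\ref{N}) for $V_2$, the map $N\to(N')^*$ is injective. Both ranks equal $\operatorname{rk}V_2$, so the pairing is perfect.

By (b) and (a), the triple $(Z,a,\omega)$ is generating and homotopic to a stabilization of $V_1$. Condition (\ref{N}) for $Z$ forces $\varpi$ to be nondegenerate. So $Z$ is itself a stabilization of $V_2$.
\end{proof}

\begin{lemma}\label{moser}
Two models over the same $B$ with homotopic generating triples have isomorphic quantizations.
\end{lemma}

\begin{proof}
Let $(V,a_t,\omega_t)$, $0\le t\le1$, be the homotopy and $(V,f_i,\theta_i)$, $i=0,1$, the models. Write $f_i=\exp\circ h_i$, where $h_i:V\to r^*TM$ preserves the fibres. With the notation (\ref{standard}), put
\begin{align*}
h_t&=a_t+(1-t)(h_0-a_0)+t(h_1-a_1),\\
\theta_t&=\theta_{\omega_t}+(1-t)(\theta_0-\theta_{\omega_0})+t(\theta_1-\theta_{\omega_1}).
\end{align*}
Together these form a model over $B\times[0,1]$ that restricts to the given ones at the ends. Let $\gamma$ be its quantization.

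At the points of the zero section we have $f_*\partial_t=0$ and $\iota_{\partial_t}\beta=\dot\theta_t=0$. Hence $(\partial_t,0)\in\Lambda$ there. By (\ref{graph}), $\sigma_1(\partial_t)$ and $\sigma_2(\partial_t,\cdot)$ vanish on the zero section. Thus $\nabla_{\partial_t}=\partial_t+v_t+O(\hbar)$, where $v_t$ is a real vertical vector field vanishing on $B$. Its flow exists near $B$ for all $t\in[0,1]$. Using this flow, and then integrating order by order in $\hbar$, we get a parallel transport in the $t$-direction. It preserves $*$, because $\nabla_{\partial_t}$ is a derivation.

Identify all the algebras with the one at $t=0$ by this transport, so that $\nabla_{\partial_t}=\partial_t$. Write $\nabla^t$ for the remaining part of $\nabla$, and $\gamma_2=\gamma_2^t+dt\wedge\nu_t$. The form $\chi$ has no $dt$-component, so (\ref{tighteq}) gives
$$\partial_t\nabla^t=-[\nu_t,\cdot\,]_*,\qquad\partial_t\gamma_2^t=\nabla^t\nu_t .$$
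For $\alpha_t=-\int_0^t\nu_s\,ds$ these equations integrate to
$$\nabla^t=\nabla^0+[\alpha_t,\cdot\,]_*,\qquad\gamma_2^t=\gamma_2^0-\nabla^0\alpha_t-\alpha_t*\alpha_t .$$
The polar part of $\nu_t$, and hence of $\alpha_t$, vanishes on $B$. At $t=1$ we get (\ref{iso}).
\end{proof}

To prove Theorem~\ref{uniqueness}, pull both models back to $B_1\times_MB_2$. A stabilization of the triple of a model $(V,f,\theta)$ by $W$ is the triple of the model $(V\oplus W,f\circ\mathrm{pr},\theta+\theta_W)$. The Poisson family of the latter is $\tau_{d\theta_W}\mathrm{pr}^!\Lambda$, which equals $\Lambda+\Lambda_W$ by (\ref{graph}). By Proposition~\ref{Q} its quantization is $Q(\Lambda)\otimes{\cal W}(W)$. The theorem now follows from Lemmas~\ref{stable} and~\ref{moser}.

\section{Families indexed by $M$}\label{ktheory}

Identify $E^*$ with $E$ by a metric. Lagrangian subbundles $L'\subset E\oplus E^*$ then correspond to orthogonal automorphisms $A$ of $E$, by
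$$A(\xi+X)=\xi-X\qquad\text{for }(X,\xi)\in L'.$$
The Lagrangians $E^*$ and $E$ correspond to $1$ and $-1$. Let $\kappa(L')\in K^{-1}$ be the class of the complexification of $A$, and put $\kappa(L)=\kappa(L_0)$. This class is homotopy invariant and additive under products. We have $\kappa(E^*)=\kappa(E)=0$, since $e^{it}$ joins $1$ to $-1$.

\begin{lemma}\label{trace}
Let $\Lambda\subset(E\oplus V)\oplus(E\oplus V)^*$ be a Lagrangian subbundle, real or complex, transversal to $V\oplus E^*$ and with $\Lambda\cap V^*=0$. Let $L'$ be its pullback to $E$. Then $L'\times V$ and $E\times V^*$ are homotopic through Lagrangian subbundles.
\end{lemma}

\begin{proof}
$\Lambda$ is the graph of a skew form on $E\times V^*$. Scaling this form to zero deforms $\Lambda$ to $E\times V^*$.

On the other hand, $\Lambda\cap V^*=0$ means that the projection $\Lambda\to V$ is onto. Let $\Lambda'$ be its kernel and $\Lambda''$ a complement. Let $g_s$ be the orthogonal map that multiplies $V$ by $1/s$ and $V^*$ by $s$. As $s\to0$, the map $g_s|_{\Lambda'}$ tends to an isomorphism onto $L'$, and $sg_s|_{\Lambda''}$ tends to an isomorphism onto $V$. So $g_s\Lambda$ tends to $L'\times V$.
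\end{proof}

Apply the lemma to the semiclassical limit of any quantization of $L$, restricted to $B$, with $E=TB$. We get $\kappa(r^!L_0)=0$. Since $r^!L_0\cong r^*L_0\times\ker dr$, this is the first assertion of Theorem~\ref{obstruction}. For the converse we need one more fact.

\begin{lemma}\label{lifting}
Over a compact base, the existence of a generating triple depends only on the homotopy class of $L'\subset E\oplus E^*$.
\end{lemma}

\begin{proof}
A homotopy $A_t$ is induced by a path of automorphisms of $E\oplus E^*$ that preserve the pairing: act by $1$ on $\xi+X$ and by $A_tA_0^{-1}$ on $\xi-X$. By compactness it suffices to treat an automorphism close to the identity. Its block $E\to E$ is invertible, so it is a product of automorphisms of the following three types. For each type we turn a generating triple $(V,a,\omega)$ for $L'$ into one for the image of $L'$.

For $\tau_b$, where $b$ is a 2-form, take $(V,a,\omega-a^*b)$. For $h\oplus(h^*)^{-1}$, take $(V,ha,\omega)$. For $(X,\xi)\mapsto(X+\tilde\pi\xi,\xi)$, where $\pi$ is a bivector, take $V\oplus E\oplus E^*$ with the map $(v,x,p)\mapsto x$ and the form
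$$\omega(v,v')+\langle p',x-av\rangle-\langle p,x'-av'\rangle-\langle p',\tilde\pi p\rangle .$$
The equations in (\ref{N}) then read $\xi=p$, $x=av+\tilde\pi p$, $a^*p+\omega(v,\cdot)=0$ and $(av,p)\in L'$. They have only the zero solution.
\end{proof}

Suppose that $M$ is compact and $\kappa(L)=0$. We use Bott's exact sequence \cite[Ch.~III, \S5]{Kar}
$$KO^0(M)\stackrel{\eta}{\longrightarrow}KO^{-1}(M)\stackrel{\otimes\C}{\longrightarrow}K^{-1}(M),$$
in which $\eta$ sends a bundle $E'$ to the class of its automorphism $-1$, and $2\eta=0$. It shows that $A\oplus(-1_{E'})\oplus1_{E''}$ is homotopic to the identity for some bundles $E'$ and $E''$. The Lagrangian corresponding to the identity is the graph of the zero bivector, so it has a generating triple. By Lemma~\ref{lifting}, $L_0\times E'\times(E'')^*$ has one too, say $(V,(a,a',a''),\omega)$.

By (\ref{onto}), $a''$ is onto. We claim that $(\ker a'',a,\omega)$ is generating for $L_0$. Let $v\in\ker a''$ and $(av,\xi)\in L_0$, and suppose that $a^*\xi+\omega(v,\cdot)$ vanishes on $\ker a''$. Then this covector equals $-(a'')^*\xi''$ for some $\xi''$. Condition (\ref{N}) for $v$ and $(\xi,0,\xi'')$ gives $v=0$ and $\xi=0$, as claimed. Thus $L$ has a model with $B=M$. The twisted Poisson and regular cases were settled in Section~\ref{models}.

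Finally let $M=G$ be a compact simple Lie group. In the left trivialization, and for a suitably scaled invariant metric, the Cartan--Dirac structure \cite{SW} is
$$L_g=\{(u-\Ad_g^{-1}u,\ u+\Ad_g^{-1}u):u\in\mathfrak g\}.$$
So $A=\Ad_g^{-1}$. The degree 3 part of the Chern character of $\kappa(L)$ is represented by a non-zero multiple of $\operatorname{tr}(A^{-1}dA)^3$. This is the Cartan 3-form of the Killing form, which is not exact. A surjective submersion with 2-connected fibres induces an injection on $H^3(\,\cdot\,,\R)$ \cite{Bu}. Hence $r^*\kappa(L)\ne0$ for every such $r$, and Theorem~\ref{obstruction} is proved.

\section{Complex Dirac structures}\label{complex}

Let now $L_0$ and $\phi_0$ be complex; for example, $L$ may be a generalized complex structure \cite{Gu}. We let $V$ be a complex vector bundle, replace germs along $B$ by formal power series, i.e.\ by sections of $\prod_k\operatorname{Sym}^kV^*$, and drop all reality conditions.

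\begin{theorem}\label{cx}
In this setting Theorems~\ref{existence} and~\ref{uniqueness} hold for all complex Dirac structures, and in the first assertion of Theorem~\ref{existence} the fibres of $r$ can be taken 4-connected. The Cartan--Dirac structure of $SO(9)$ still has no quantization with $B=M$.
\end{theorem}

\begin{proof}
Three points of the earlier proofs have to be adapted.

First, a map $f$ is now $\exp\circ h$, where $h$ is a formal series from $V$ to $r^*TM\otimes\C$ without constant term. Pullback by $f$ means substituting $h$ into Taylor series in normal coordinates. It obeys the chain rule. The identities used for $f^!$, $H$, $\tau_\beta$ and $Q$ are identities between derivatives, so they remain valid.

Second, the vector field $v_t$ in Lemma~\ref{moser} has no constant term. It therefore acts on each finite-dimensional space of jets, and its flow is found by solving linear differential equations.

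Third, in Proposition~\ref{universal} we use complex bundles throughout, so that $\Pf$ is complex-valued, and we put $B=\{\Pf\notin(-\infty,0]\}$. Rescale $(\omega+a^*\epsilon)|_{F'}$ by the principal $j$-th root of $\Pf$. This shows that a fibre of $r$ is the product of a contractible space with $SL(2j,\C)/Sp(2j,\C)\simeq SU(2j)/Sp(j)$, which is 4-connected.

For the last assertion, suppose that such a quantization exists. Pull Lemma~\ref{trace} back along a generator $S^7\to SO(9)$ of $\pi_7SO(9)=\pi_7O=\Z$. The bundle $E$ is trivial. Since $\tilde K^0(S^7)=0$, there is a trivial bundle $V'$ of even rank such that $V\oplus V'$ is trivial. The Lagrangians $V'$ and $(V')^*$ are homotopic, through the graphs of the multiples of a symplectic form. Hence $L\times(V\oplus V')$ is homotopic to the constant Lagrangian $E\times(V\oplus V')^*$.

The complex Lagrangian Grassmannian is $O(2N)/U(N)$, and $L\times(V\oplus V')$ is obtained from a constant Lagrangian by applying $A\oplus1\in O(2N)$. So the class of $A|_{S^7}$ in $\pi_7O$ comes from $\pi_7U$. The image of $\pi_7U$ is $2\Z$, because complexification $\pi_7O\to\pi_7U$ is an isomorphism.

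But $\Ad|_{S^7}$ is the clutching function of $\bigwedge^2P$, where $P$ is the rank 9 bundle on $S^8$ defined by our generator. Put $x=[P\otimes\C]-9$, a generator of $\tilde K^0(S^8)$. Then $x^2=0$, and the Adams operation gives $\psi^2x=16x$. Therefore
$$[{\textstyle\bigwedge^2}P\otimes\C]=\tfrac12\bigl((9+x)^2-9-16x\bigr)=36+x .$$
So $A|_{S^7}$ generates $\pi_7O$, a contradiction.
\end{proof}

\section{The argument using the Formality theorem}\label{formality}

It remains to prove Proposition~\ref{Q}. We use Kontsevich's $L_\infty$-morphism $\cU=(\cU_n)$ from multivector fields to polydifferential operators on a vector space, and the following properties of it \cite[\S\S6--7]{K1}.
\begin{enumerate}
\item $\cU_1$ is the Hochschild--Kostant--Rosenberg map. On multivectors of degrees $k_1,\dots,k_n$, the value of $\cU_n$ is an operator with $m=\sum k_i-2n+2$ arguments.
\item $\cU$ is equivariant under linear maps. For $n\ge2$, $\cU_n$ vanishes if one of its arguments is a linear vector field.
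\item $\cU_n$ is a sum over graphs without multiple edges, with $n$ vertices in the upper half-plane and $m$ on its boundary. The weight of a graph is the integral, over the configuration space, of a product of 1-forms attached to the edges.
\end{enumerate}
The weight vanishes if a boundary vertex is isolated, or if $n\ge2$ and an interior vertex is isolated, because the integrand is then pulled back from a space of smaller dimension. Hence the operators $\cU_n(\dots)$ vanish when one of their arguments is $1$. For the same reason $\cU_n(c,\dots)=0$ for $n\ge2$ and a constant $c$.

Trivialize $V$ locally and extend $\cU$ multilinearly over $\Omega(B)$. The $k$-form component of (\ref{MC}) is multiplied by $\hbar^{1-k}$ when we replace $\sigma$ by
$$\sigma_\hbar=\hbar\sigma_0+\sigma_1+\hbar^{-1}\sigma_2$$
and $\psi$ by $\psi/\hbar$. So $d\sigma_\hbar+\frac12[\sigma_\hbar,\sigma_\hbar]=\psi/\hbar$. With $m_0$ the ordinary product, put
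$$\gamma=m_0+\sum_{n\ge1}\frac1{n!}\,\cU_n(\sigma_\hbar,\dots,\sigma_\hbar).$$
Consider a term with $i$, $j$ and $k$ copies of $\sigma_0$, $\sigma_1$ and $\sigma_2$. It is a $(j+2k)$-form with values in operators with $2-j-2k$ arguments, so it vanishes unless $j+2k\le2$. Its order in $\hbar$ is at least $i-k$. The series therefore converges, and
$$\gamma_0=m_0+\hbar\,\cU_1(\sigma_0)+O(\hbar^2),\quad\gamma_1=\sigma_1+O(\hbar),\quad\gamma_2=\hbar^{-1}\sigma_2+O(1).$$
The $L_\infty$ relations give
$$d\gamma+\tfrac12[\gamma,\gamma]=\sum_{n\ge0}\frac1{n!}\,\cU_{n+1}(\psi/\hbar,\sigma_\hbar,\dots,\sigma_\hbar)=\psi/\hbar,$$
since $\psi$ is constant along the fibres.

A change of trivialization acts on $\sigma_\hbar$ by a linear map, followed by the addition of a 1-form with values in linear vector fields. By property 2 it acts on $\gamma$ in the same way. So the local families glue to a family $Q(\Lambda)$, which clearly commutes with pullbacks and with isomorphisms of vector bundles.

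Finally consider $\Lambda+\Lambda_W$, using a symplectic frame of $W$. By property 2, $\sigma_1^W$ contributes only through $\cU_1$. The bivector $\sigma_0^W$ is constant. A vertex carrying it receives no edge, and its two edges must end at two different vertices that depend on the $W$-coordinates. These can only be boundary vertices or a vertex carrying $\sigma_2^W$.

In a graph contributing to $\gamma_1$ or $\gamma_2$ there is at most one such vertex, so $\sigma_0^W$ does not occur. A vertex carrying $\sigma_2^W$ is then isolated, so $\sigma_2^W$ also contributes only through $\cU_1$. Thus $\gamma_1$ and $\gamma_2$ are the required sums.

In a graph contributing to $\gamma_0$, each vertex carrying $\sigma_0^W$ is joined to the two boundary vertices and to nothing else. Fix these at $0$ and $1$. The weight then factorizes by Fubini's theorem, and the vertices carrying $\sigma_0^W$ sum up to the Moyal product. Hence $Q(\Lambda+\Lambda_W)=Q(\Lambda)\otimes{\cal W}(W)$.

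\appendix
\section{Conventions on Dirac structures}

On $TM\oplus T^*M$ we use the pairing $\xi_1(X_2)+\xi_2(X_1)$ and the bracket
$$[(X_1,\xi_1),(X_2,\xi_2)]=\bigl([X_1,X_2],\ {\cal L}_{X_1}\xi_2-\iota_{X_2}d\xi_1-\phi(X_1,X_2,\cdot)\bigr).$$
Every exact Courant algebroid has this form after a choice of splitting \cite{SW}. A {\df $\phi$-Dirac structure} is a Lagrangian (i.e.\ maximal isotropic) subbundle whose sections are closed under the bracket. It is {\df regular} if its projection to $TM$ has constant rank, and {\df twisted Poisson} if it is the graph of a bivector. A formal Dirac structure is defined in the same way, as a direct summand over $C^\infty(M,\C)[[\hbar]]$.

The sign of $\phi$ in the bracket is chosen so that the gauge transformation $\tau_\beta(X,\xi)=(X,\xi+\iota_X\beta)$ takes $\phi$-Dirac structures to $(\phi+d\beta)$-Dirac structures. The sign of $\tilde\sigma_0$ in (\ref{graph}) is matched with that of the Schouten bracket, as in \cite{S1}. A different sign convention for the Gerstenhaber bracket only replaces $*$ by the opposite product in (\ref{tighteq}).

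If $f:P\to M$ is transversal to the projection of $L$ to $TM$, in particular if $f$ is a submersion, then
$$f^!L=\{(Z,f^*\xi):(f_*Z,\xi)\in L\}$$
is an $f^*\phi$-Dirac structure on $P$. This operation is compatible with composition of maps and with gauge transformations. We write $f^*L$ for the pullback of $L$ as a vector bundle.

\begin{thebibliography}{99}
\bibitem{AM} Y.~Ait Mohamed, M.~Mayrand, \emph{Integration and quantization of 1-shifted coisotropics}, arXiv:2610.10151.
\bibitem{AlM} A.~Alekseev, E.~Meinrenken, \emph{Dirac structures and Dixmier--Douady bundles}, arXiv:0907.1257.
\bibitem{BGNT} P.~Bressler, A.~Gorokhovsky, R.~Nest, B.~Tsygan, \emph{Formality theorem for gerbes}, arXiv:1308.3951.
\bibitem{Bu} N.~Buchdahl, \emph{On the relative de Rham sequence}, Proc. Amer. Math. Soc. 87 (1983).
\bibitem{CFT} A.~Cattaneo, G.~Felder, L.~Tomassini, \emph{From local to global deformation quantization of Poisson manifolds}, math/0012228.
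\bibitem{Fe} B.~Fedosov, \emph{A simple geometrical construction of deformation quantization}, J. Differential Geom. 40 (1994).
\bibitem{Gi} E.~Giroux, \emph{Formes g\'en\'eratrices d'immersions lagrangiennes}, C. R. Acad. Sci. Paris 306 (1988).
\bibitem{Gu} M.~Gualtieri, \emph{Generalized complex geometry}, Ann. of Math. 174 (2011).
\bibitem{Kar} M.~Karoubi, \emph{K-theory: an introduction}, Springer, 1978.
\bibitem{Ka} M.~Kashiwara, \emph{Quantization of contact manifolds}, Publ. RIMS 32 (1996).
\bibitem{K1} M.~Kontsevich, \emph{Deformation quantization of Poisson manifolds}, Lett. Math. Phys. 66 (2003).
\bibitem{K2} M.~Kontsevich, \emph{Deformation quantization of algebraic varieties}, Lett. Math. Phys. 56 (2001).
\bibitem{La} F.~Latour, \emph{Transversales lagrangiennes, p\'eriodicit\'e de Bott et formes g\'en\'eratrices pour une immersion lagrangienne dans un cotangent}, Ann. Sci. \'Ecole Norm. Sup. 24 (1991).
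\bibitem{S1} P.~\v Severa, \emph{Quantization of Poisson families and of twisted Poisson structures}, math/0205294.
\bibitem{S2} P.~\v Severa, \emph{On deformation quantization of Dirac structures}, math/0511403.
\bibitem{SW} P.~\v Severa, A.~Weinstein, \emph{Poisson geometry with a 3-form background}, math/0107133.
\bibitem{Ts} B.~Tsygan, \emph{A microlocal category associated to a symplectic manifold}, arXiv:1512.02747.
\bibitem{Vo} Yu.~Vorobjev, \emph{Coupling tensors and Poisson geometry near a single symplectic leaf}, Banach Center Publ. 54 (2001).
\end{thebibliography}

\end{document}
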